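\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb}

\newcommand\F{\mathbb{F}}
\newcommand\Z{\mathbb{Z}}
\newcommand\R{\mathbb{R}}
\newcommand\bT{\mathbb{T}}
\newcommand\E{\mathbb{E}}
\newcommand\cC{\mathcal{C}}
\newcommand\cD{\mathcal{D}}
\newcommand\cK{\mathcal{K}}
\newcommand\cM{\mathcal{M}}
\newcommand\cP{\mathcal{P}}
\newcommand\cX{\mathcal{X}}
\newcommand\p{\mathfrak{p}}
\newcommand\Tr{\mathrm{Tr}}
\newcommand\Res{\mathrm{Res}}
\newcommand\rk{\mathrm{rk}}
\newcommand\eps{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\begin{abstract}
We show that the Fermat quotients of a fixed element $\alpha\in\F_q(T)^{\times}$ are equidistributed as the prime varies if and only if $q$ is odd and $\alpha$ is not a $p$th power, where $p$ is the characteristic. This settles the analogue for $\F_q[T]$ of Katz's conjecture on Wieferich quotients in the multiplicative group, over every finite field and with a power saving. The same estimate shows that the roots of purely inseparable congruences are equidistributed to prime moduli for every odd $q$.
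\end{abstract}

\title{Reciprocity laws and Fermat quotients over every finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

In \cite{katz}, Nicholas Katz formulated equidistribution conjectures for the Wieferich quotients of a point on a commutative algebraic group. For the multiplicative group, the prediction is that numbers such as
\[
 \frac{2^{p-1}-1}{p^2}\in\R/\Z
\]
become equidistributed as the prime $p$ varies. Equidistribution is known when the base is allowed to vary for a given large prime \cite{HBheilbronn}, but for a fixed base the problem is open.

In this paper, we solve the corresponding problem for $\F_q[T]$. Write $p$ for the characteristic, and fix $\alpha\in\F_q(T)^{\times}$. If $P$ is a monic prime of degree $N$ at which $\alpha$ is a unit, the Fermat quotient $\phi_P(\alpha)$ is the residue of $(\alpha^{q^N-1}-1)/P$ modulo $P$. It defines a point
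\[
 \phi_P(\alpha)/P\in\bT:=\F_q((T^{-1}))/\F_q[T].
\]
We prove in Corollary \ref{fermatcor} that if $q$ is odd and $\alpha$ is not a $p$th power, then the proportion of primes of degree $N$ for which the first $L$ digits of this point take prescribed values is
\[
 q^{-L}+O(q^{-\delta N}),
\]
uniformly in $L$, with $\delta>0$ depending only on $p$. Neither hypothesis can be dropped. The Fermat quotients of a $p$th power vanish, and in characteristic $2$ the residue theorem obstructs equidistribution (Proposition \ref{char2}).

A second application concerns roots of congruences. Over $\Z$, the roots of an irreducible non-linear polynomial are equidistributed when all moduli are allowed \cite{hooley}. The statement for prime moduli is a long-standing conjecture, whose quadratic case was proved in \cite{DFI,toth}. Corollary \ref{rootcor} proves its analogue for the irreducible polynomials $X^{p^j}-\alpha$, for every $j\ge1$ and every odd $q$.

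Fermat quotients of polynomials are known to be governed by derivatives (see \cite{sauerbergshu,thakur}). This reduces both results to a bound for the sums
\[
 \sum_{\deg P=N}\psi\Bigl(\sum_{P(x)=0}\frac{g(x)}{P'(x)^d}\Bigr),
\]
where $\psi$ is an additive character, $g$ is a rational function, and $d$ is $2$ or a power of $p$. That bound is Theorem \ref{mainthm}.

The closest earlier work is that of Sawin and Shusterman \cite{SS1,SS2}. They split sums over $\F_q[T]$ into families $a+s^p$, on which the M\"obius function is essentially a Dirichlet character in $s$, a phenomenon studied by Conrad, Conrad and Gross \cite{CCG}. The resulting sums are very short compared with their moduli, and the cohomological estimates used for them require $q$ to be large in terms of $p$. For instance, the twin prime theorem of \cite{SS1} assumes $q>685090p^2$. Prime fields are out of reach of those estimates, and our main concern is to avoid any lower bound on $q$.

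We do so by estimating only a small proportion of the short sums. After writing the von Mangoldt function as a convolution in two variables $(a,b)$, we move both variables at once, along lines
\[
 (a+V_1s^Q,\ b+V_2s^Q)
\]
for a power $Q$ of $p$. Reciprocity laws express the summand on such a line as a product of local factors, at the primes dividing two Wronskians and a determinant. When these three polynomials have only small prime factors, the Cauchy--Schwarz inequality and Weil's bound give cancellation, whatever the size of $q$. We then show that, as the direction varies, these exceptional lines can be weighted so as to cover the space of pairs $(a,b)$ almost uniformly.

Several of the ingredients have well-known antecedents. The treatment of factorable moduli is the $q$-analogue of van der Corput's method, as in \cite{GR,HBlargest}, and Heath-Brown \cite{HBlargest} restricted to such moduli in order to bound the largest prime factor of $n^3+2$ from below. The use of a cross product in Lemma \ref{momentlemma} is modelled on his Type II estimate in \cite{HBprimes}. The principle that random lines sample any bounded function well is familiar from complexity theory \cite{CG}.

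The paper has four sections. Section \ref{linesn} establishes cancellation on a single line with factorable moduli. In Section \ref{friablesn}, we construct a well-distributed weight on the polynomials whose derivatives have only small prime factors. Section \ref{avsn} shows that our weights become almost constant on averaging over directions. These results are combined in Section \ref{primesn}, which also contains the applications. Readers interested only in the statements can go directly to \S\ref{fermatsn}.

\subsection*{Notation}

We write $A=\F_q[T]$, with $A_{<M}$ the space of polynomials of degree less than $M$, and $\cM_m$ the set of monic polynomials of degree $m$. Primes are monic, $f'$ is the derivative of $f$, and $\mu,\Lambda$ are the M\"obius and von Mangoldt functions. The $p$th powers in $A$ form the ring $R=\F_q[U]$, where $U=T^p$, and we put $R_{<j}=R\cap A_{<pj}$. We set $\psi(x)=\exp(2\pi i\,\Tr_{\F_q/\F_p}(x)/p)$, and write $\E$ for the mean over a finite set. Except in Proposition \ref{char2} and the discussion opening \S\ref{fermatsn}, $q$ is odd.

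In \S\S\ref{linesn}--\ref{avsn} we fix a real number $0<\eps<1$, let $N$ be large, and put
\[
 \ell=\lfloor\eps N\rfloor,\quad \sigma=\Bigl\lfloor\frac{\ell}{10p^2}\Bigr\rfloor,\quad \kappa=\Bigl\lfloor\frac{\sigma}{20p^2}\Bigr\rfloor,\quad r=\Bigl\lfloor\frac{\kappa}{10p^2}\Bigr\rfloor,\quad k=\Bigl\lfloor\frac{r}{2p}\Bigr\rfloor.
\]
All of these grow linearly with $N$. We write $X\lesssim Y$ to mean $|X|\le q^{o(N)}Y$. In those sections, the $o(N)$ and all implied constants depend only on $q$, $\eps$ and the exponent $d$ of Definition \ref{admdef}.

\tableofcontents

\section{Reciprocity laws along lines}\label{linesn}

A sum over the roots of a polynomial can often be rewritten as a sum of residues, and hence as a sum over the remaining poles of a differential. If the polynomial moves in a family for which those poles stay fixed, the sum becomes a periodic function of the parameter. Our aim in this section is to exploit this for a product of two moving polynomials.

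\subsection{Good lines}

\begin{definition}
A \emph{progression} in $A_{<M}$ is a coset of a subspace $zA_{<M'}$, where $z\in A$ is non-zero and $\deg z+M'\le M$. We call $z$ its modulus and $M-M'$ its codimension. A progression in $\cM_N$ is the translate by $T^N$ of a progression in $A_{<N}$.
\end{definition}

\begin{definition}\label{admdef}
For $g\in\F_q(T)^{\times}$ and an integer $d\ge2$, say that $(g,d)$ is \emph{admissible} if either $d=2$, or $d$ is a power of $p$ and $g'\ne0$. We then set $Q=\max(p,d)$. The \emph{size} of $g$ is the larger of the degrees of its numerator and denominator.
\end{definition}

For the rest of the section, fix an admissible pair with $g$ of size at most $\ell$, and a progression $\cP\subset\cM_N$ of codimension at most $\ell$. If $f\in\cP$ is squarefree and coprime to the denominator of $g$, set
\[
 F(f):=\psi\Bigl(\sum_{f(x)=0}\frac{g(x)}{f'(x)^d}\Bigr),
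\]
the sum being over roots in $\bar{\F}_q$. Set $F(f)=0$ for all other $f\in\cM_N$. Given $m+n=N$, let $G$ be either of the functions
\[
 (a,b)\mapsto\mu(a)F(ab),\qquad (a,b)\mapsto\mu(b)F(ab)
\]
on $\cM_m\times\cM_n$.

\begin{definition}
A \emph{direction} is a triple $(v_1,v_2,z)\in A\times A\times R$ with $v_1z\ne0$ and $\deg v_i\le\ell$, such that $V_1:=v_1z$ and $V_2:=v_2$ satisfy
\[
 \deg V_1+41dQ\ell\le m,\qquad \deg V_2+41dQ\ell\le n.
\]
We allow $v_2=0$, in which case the last condition is vacuous. The \emph{line} through $(a,b)$ in this direction consists of the pairs
\[
 (a_s,b_s):=(a+V_1s^Q,\ b+V_2s^Q),\qquad s\in A_{<40d\ell}.
\]
\end{definition}

The lines in a given direction partition $\cM_m\times\cM_n$. Since $z$ and $s^Q$ have derivative zero, the polynomials
\[
 W_1:=a'v_1-av_1',\qquad W_2:=b'v_2-bv_2',\qquad c:=aV_2-bV_1
\]
are the same for all points $(a,b)$ of a line.

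\begin{definition}\label{gooddef}
Call a polynomial \emph{friable} if it is non-zero and every prime power dividing it has degree at most $4\ell$. Say that a line is \emph{good} if
\begin{enumerate}
 \item $W_1$ is the product of a friable polynomial and a prime $P_0\nmid z$ of degree $5\ell$;
 \item either $v_2=0$ or $W_2$ is friable;
 \item $c$ is friable, with $\deg c\ge\max(\deg V_1,\deg V_2)$.
\end{enumerate}
\end{definition}

\subsection{Local factors}

Take a good line. Let $S$ be the set of primes dividing $v_1W_1c$, the numerator or denominator of $g$, the modulus of $\cP$, or (when $v_2\ne0$) the product $v_2W_2$. Choose a root $x_0$ of $P_0$, and write $k_0=\F_q(x_0)$, with quadratic character $\chi_0$. Set $u=a/V_1$ and
\[
 Z(s):=u(x_0)+s(x_0)^Q\in k_0.
\]

\begin{lemma}\label{locallemma}
On a good line we have $G(a_s,b_s)=C\prod_{\p\in S}G_{\p}(s)$, with $|C|\le1$ and $|G_{\p}|\le1$, such that the following hold.
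\begin{enumerate}
 \item For $\p\ne P_0$, the function $G_{\p}$ is periodic modulo a power of $\p$ of degree at most $17d\ell$.
 \item Whenever $P_0\nmid a_sb_s$, we have
 \[
  G_{P_0}(s)=\chi_0(Z(s))^{\iota}\,\psi(\Tr_{k_0/\F_q}\rho(Z(s))),
 \]
 where $\iota\in\{0,1\}$, and $\rho\in k_0[Z^{-1}]$ has a pole at $0$ of order less than $d$ and prime to $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $f=a_sb_s$. We deal in turn with the support of $G$, the additive character and the M\"obius function.

As $s$ varies, $f$ changes by polynomials of degree less than $N-\ell$. The condition $f\in\cP$ therefore amounts to a condition independent of $s$, together with a congruence to the modulus of $\cP$. A repeated prime factor of $a_s$ divides $W_1$, and a common factor of $a_s$ and $b_s$ divides $c$. A repeated prime factor of $b_s$ divides $W_2$, and when $v_2=0$ we have $b\mid c$. Thus the support of $G$ on the line is either empty or cut out by one local condition at each $\p\in S$. We set $G_{\p}(s)=0$ when the condition at $\p$ fails, so may now assume that $f$ is squarefree and coprime to the denominator of $g$.

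Consider the differential $\omega=(H_1/a_s+H_2/b_s)\,dT$, where
\[
 H_1=g\,(v_1/W_1)^{d-1}(-V_1/c)^d,\qquad H_2=g\,(v_2/W_2)^{d-1}(V_2/c)^d,
\]
and $H_2:=0$ if $v_2=0$. At a root $x$ of $a_s$ not lying over $S$, we have $a_s'=W_1/v_1$ and $b_sV_1=-c$, so $\Res_x\omega=g(x)/f'(x)^d$. The same holds at roots of $b_s$ not lying over $S$. All other finite poles of $\omega$ lie over $S$. Since $\deg H_i\le d\ell$ by Definition \ref{gooddef}(3), there is no pole at infinity. The residue theorem then gives
\[
 \sum_{f(x)=0}\frac{g(x)}{f'(x)^d}=\sum_{\p\in S}\Bigl(\sum_{\p(x)=f(x)=0}\frac{g(x)}{f'(x)^d}-\sum_{\p(x)=0}\Res_x\omega\Bigr).
\]
The term indexed by $\p$ lies in $\F_q$. If the poles of $H_1,H_2$ at $\p$ have order at most $o$, this term depends only on $s$ modulo $\p^{o+2}$, because $a_s$ and $b_s$ vanish at most simply there.

Now let $\chi$ be the quadratic character of $\F_q$. Pellet's formula says that
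\[
 \mu(a_s)=\pm\chi\Bigl(\prod_{a_s(x)=0}a_s'(x)\Bigr),
\]
with the sign depending only on $q$ and $m$. By Weil reciprocity, the norms to $\F_q$ of the tame symbols $\{a_s,W_1/v_1\}$ at all places have product $1$. At a prime $\p\notin S$, the symbol is $1/a_s'$ if $\p\mid a_s$, and is $1$ otherwise. At infinity it is independent of $s$, and at $\p\in S$ it depends only on $s$ modulo $\p^2$. Hence $\mu(a_s)$ is a constant multiple of a product, over $\p\in S$, of signs depending only on $s$ modulo $\p^2$. If $P_0\nmid a_s$, the sign at $P_0$ is $\chi_0(a_s(x_0))$, a constant multiple of $\chi_0(Z(s))$. The same argument applies to $\mu(b_s)$ when $v_2\ne0$, with trivial sign at $P_0$ if $P_0\nmid b_s$. When $v_2=0$, the value $\mu(b_s)$ is constant.

For $\p\ne P_0$, friability allows us to take $\deg\p^{o}\le(12d+1)\ell$, and $\deg\p^2\le8\ell$. Including the $\p$-part of the modulus of $\cP$ gives a period of degree at most $(12d+10)\ell\le17d\ell$, which proves (1).

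For (2), it remains to calculate $\Res_{x_0}\omega$ when $P_0\nmid a_sb_s$. The term $H_2/b_s$ is regular at $x_0$. Since $u'=W_1/(v_1V_1)$, we have
\[
 \frac{H_1}{a_s}=\frac{g\,(-c)^{-d}}{(u')^{d-1}(u+s^Q)}.
\]
The function $u'$ has a simple zero at $x_0$, and $d-1<Q$, so we may replace $s^Q$ with the constant $s(x_0)^Q$ without changing the residue. As $p$ is odd, there is a formal parameter $\tau$ at $x_0$, defined over $\bar{\F}_q$, with $u=u(x_0)+\tau^2$. Writing $g\,(-c\tau')^{-d}=\sum_ig_i\tau^i$, the residue becomes
\[
 2^{1-d}\,\Res_{\tau=0}\frac{\sum_ig_i\tau^i}{\tau^{d-1}(Z+\tau^2)}\,d\tau
 =2^{1-d}\sum_{0\le2j\le d-2}(-1)^j\,\frac{g_{d-2-2j}}{Z^{j+1}}.
\]
Its coefficients lie in $k_0$, since it can also be calculated using the parameter $T-x_0$. For $d=2$ it has a simple pole, as $g_0\ne0$. If $d$ is a power of $p$, then $g_1$ is a non-zero multiple of $g'(x_0)$, which is non-zero because $g'\ne0$ has size at most $2\ell<\deg P_0$. The pole then has order $(d-1)/2$, which is prime to $p$.
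\end{proof}

\subsection{Cancellation on a good line}

We will use Weil's bound in the following form \cite[\S3]{deligne}. Let $f_1\ne0$ and $f_2$ be rational functions of bounded degree over $k_0$, such that $f_2$ has a pole of order prime to $p$. Then the sum of $\chi_0(f_1(Z))\psi(\Tr_{k_0/\F_q}f_2(Z))$, over those $Z\in k_0$ at which it is defined, is $O(|k_0|^{1/2})$.

\begin{proposition}\label{lineprop}
The mean of $G$ over any good line is $O(q^{-\delta_1N})$, for some $\delta_1>0$ depending only on $p$, $d$ and $\eps$.
\end{proposition}
\begin{proof}
Write $K(Z)=\chi_0(Z)^{\iota}\psi(\Tr\,\rho(Z))$, with $K(0)=0$. At most two classes of $s$ modulo $P_0$ have $P_0\mid a_sb_s$, so replacing $G_{P_0}(s)$ with $K(Z(s))$ changes the mean by $O(q^{-5\ell})$.

The periods found above for the other factors have total degree $O(dN)$, with an absolute implied constant. We may thus collect those factors into functions $f_1,\ldots,f_J$, with $J\ge1$ bounded in terms of $\eps$, where $f_i$ is periodic modulo a polynomial $M_i$ coprime to $P_0$ and of degree at most $34d\ell$. Then $f_i$ is invariant under the subgroup $\Gamma_i=M_iA_{<5\ell}$ of $A_{<40d\ell}$, and the homomorphism $s\mapsto s(x_0)^Q$ maps $\Gamma_i$ bijectively onto $k_0$.

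Write $\Delta_hf(s)=f(s+h)\overline{f(s)}$. For any function $f$, averaging over $\Gamma_J$ and applying Cauchy--Schwarz gives
\[
 |\E_s\,f(s)f_J(s)|^2\le\E_{h\in\Gamma_J}\E_s\,\Delta_hf(s).
\]
Each $\Delta_hf_i$ is still $\Gamma_i$-invariant and bounded by $1$. Induction and H\"older's inequality therefore give
\[
 \Bigl|\E_s\,K(Z(s))\prod_if_i(s)\Bigr|^{2^J}\le\E_{h_1,\ldots,h_J\in k_0}\,\E_{Z\in k_0}\,\Delta_{h_1}\cdots\Delta_{h_J}K(Z).
\]
The right-hand side is a power of a Gowers norm, which we estimate as in \cite{FKM}. For all but a proportion $O(|k_0|^{-1})$ of the tuples $(h_i)$, the $2^J$ subset sums are distinct. The corresponding alternating sum of translates of $\rho$ then has a pole of order prime to $p$, so the inner mean is $O(|k_0|^{-1/2})$. Since $|k_0|=q^{5\ell}$, the result follows.
\end{proof}

\section{Friable derivatives}\label{friablesn}

We next need a plentiful supply of good lines. Because
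\begin{equation}\label{wronskeqn}
 (av^{p-1})'=v^{p-2}(a'v-av'),
\end{equation}
this is mainly a matter of finding polynomials with friable derivative. Derivatives form a subspace of $A_{<M}$ of codimension about $M/p$, so it is not enough to know that friable polynomials have positive density.

\subsection{Balanced functions}

\begin{definition}
Say that a function $\gamma$ on $A_{<M}$ is \emph{balanced to depth $\theta$} if $\gamma\lesssim1$, and the mean of $\gamma$ over every progression of codimension at most $\theta$ is $\lesssim q^{-\kappa}$.
\end{definition}

Given $\ell\le M\le3N$, fix an expression for $M$ as a sum of integers in $[\ell,2\ell]$. Let $\cX_M\subset\cM_M$ be the set of products of distinct primes having those degrees. The number of factors is bounded, so $q^M\lesssim|\cX_M|$ by the prime polynomial theorem. A non-zero polynomial of degree $O(N)$ has $O(1)$ divisors in $\cX_M$.

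\begin{definition}
For $2\ell\le M\le3N$, define $\beta_M\colon A_{<M}\to\R_{\ge0}$ by $\beta_M(0)=0$ and
\[
 \beta_M(f):=q^{M-\ell}\,\E_{x\in\cX_{M-\ell}}1_{x\mid f}\qquad(f\ne0).
\]
\end{definition}

\begin{lemma}\label{betalemma}
We have $\beta_M\lesssim1$. If $\beta_M(f)\ne0$, then $\deg f\ge M-\ell$, and the prime powers dividing $f$ have degree at most $2\ell$. The mean of $\beta_M$ over a progression of codimension $\theta<\ell$ differs from $1$ by at most $q^{\theta-\ell}$.
\end{lemma}
\begin{proof}
The first two statements are immediate. The modulus $z$ of the progression has degree less than $\ell$, so is coprime to each $x\in\cX_{M-\ell}$, and $zA_{<M-\theta}\to A/x$ is then surjective. The proportion of the progression divisible by $x$ is thus exactly $q^{\ell-M}$. Omitting $f=0$ changes the mean by at most $q^{M-\ell}/q^{M-\theta}$.
\end{proof}

\subsection{Orthogonal lattices}

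The ring $A$ is a free $R$-module on $1,T,\ldots,T^{p-1}$. Define the \emph{height} of $x\in A$ to be $\lfloor\deg x/p\rfloor$, which is the largest degree in $U$ of its coordinates. Say that $x$ is \emph{primitive} if its coordinates are coprime; squarefree polynomials are primitive. Let $\langle x,y\rangle\in R$ be the coordinate of $T^{p-1}$ in $xy$. This is the standard pairing on $R^p$, with the order of the coordinates of one argument reversed. The space of derivatives is
\[
 \cD=\{f\in A:\langle f,1\rangle=0\}.
\]
We write $\cD(i)=\cD\cap A_{<pi}$, which has dimension $(p-1)i$.

For primitive $x$, put $L_x=\{y\in A:\langle x,y\rangle=0\}$ and $L_x(i)=L_x\cap A_{<pi}$. By the splitting of vector bundles on the projective line, or the theory of minimal bases \cite{forney}, the $R$-module $L_x$ has a basis $y_1,\ldots,y_{p-1}$ with the following two properties. The heights $\lambda_1\le\dots\le\lambda_{p-1}$ of the basis vectors sum to the height of $x$, and $\sum z_jy_j$ has height $\max_j(\deg_Uz_j+\lambda_j)$. In particular,
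\begin{equation}\label{latticeeqn}
 \dim L_x(i)=(p-1)i-\mathrm{height}(x)\qquad\text{for }i\ge\lambda_{p-1}.
\end{equation}
This applies whenever $L_x(i)$ contains $p-1$ elements which are linearly independent over $R$.

Now fix $M$ with $100p\ell\le M\le3N$. Let $\lambda$ be the least integer such that $p(p\lambda+\sigma)\ge M$, and set
\[
 h:=(p-1)\lambda,\qquad B:=\lambda+\sigma.
\]
Thus $M\le p(h+B)<M+p^2$ and $pB\ge100\ell$.

\begin{definition}
Say that $x$ is \emph{regular} if it is primitive of height $h$, with $\lambda_{p-1}\le\lambda+\sigma/2$.
\end{definition}

\begin{lemma}\label{reglemma}
Only $O(q^{ph-\sigma/2})$ primitive elements of height $h$ fail to be regular.
\end{lemma}
\begin{proof}
For such an $x$ we have $\lambda_1<\lambda-\sigma/(2p-4)$. Hence $x$ is orthogonal to a primitive $y$ whose height $i$ satisfies $(p-1)i<h-\sigma/2$. There are $O(q^{pi})$ elements $y$ of height $i$. By \eqref{latticeeqn} applied to $L_y$, each primitive one is orthogonal to $O(q^{(p-1)h-i})$ elements of height $h$. Summing over $i$ gives the bound.
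\end{proof}

The next lemma says that for most $x$, the short vectors of $L_x$ are friable with the expected frequency. The reason is that $p-1$ such vectors determine $x$ as their cross product, and are themselves constrained only by congruences to small moduli.

\begin{lemma}\label{momentlemma}
Take $j\le\sigma$ and $0\ne z\in R$ with $\deg_Uz\le j$. Let $\cC$ be a coset of $zA_{<p(B-j)}$ in $A_{<pB}$, and put $\gamma=(\beta_{pB}-1)1_{\cC}$. Then
\[
 \sum_{x\text{ regular}}\Bigl(\sum_{y\in L_x(B)}\gamma(y)\Bigr)^{p-1}\lesssim q^{-\sigma/2}X,
\]
where $X:=q^{ph+(p-1)^2\sigma}=q^{p(p-1)B-(p-1)\sigma}$.
\end{lemma}
\begin{proof}
Expand the power as a sum over tuples $\mathbf{y}=(y_1,\ldots,y_{p-1})$ in $L_x(B)$, with weight $\gamma(\mathbf{y})=\prod_i\gamma(y_i)\lesssim1$. For regular $x$, the space $L_x(B)$ has $q^{(p-1)\sigma}$ elements, and a submodule of $L_x$ of smaller rank contains a proportion at most $q^{-\sigma/2}$ of them. We may therefore discard the $R$-linearly dependent tuples. By \eqref{latticeeqn}, any primitive $x$ of height $h$ has at most $q^{(p-1)^2\sigma}$ independent tuples. Lemma \ref{reglemma} thus allows us to extend the remaining sum to all such $x$.

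For any tuple $\mathbf{y}$ in $A_{<pB}$, regard the $p$ maximal minors of its matrix of coordinates as sections of $\mathcal{O}((p-1)(B-1))$ on the projective $U$-line. If $\mathbf{y}$ is independent, let $D(\mathbf{y})$ be the divisor of their common zeros. There are then exactly $q-1$ primitive elements orthogonal to $\mathbf{y}$, and their height is $(p-1)(B-1)-\deg D(\mathbf{y})$. It therefore suffices to bound the sum of $\gamma(\mathbf{y})$ over the independent tuples with
\[
 \deg D(\mathbf{y})=e_0:=(p-1)(\sigma-1).
\]

We replace this condition with the truncated M\"obius sum
\[
 I(\mathbf{y}):=\sum_{\deg D_1=e_0}\ \sum_{\deg D_2\le\sigma}\mu(D_2)\,1_{\text{all minors vanish on }D_1+D_2}
\]
over effective divisors, which has $O(q^{p\sigma})$ terms. It agrees with the required indicator function for independent tuples with $\deg D(\mathbf{y})\le e_0+\sigma$. An independent tuple with $\deg D(\mathbf{y})=e_0+i$ is orthogonal to a primitive element of height $h-i$. By \eqref{latticeeqn}, the number of such tuples is
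\[
 O\bigl(q^{p(h-i)}\,q^{(p-1)((p-1)\sigma+i)}\bigr)=O(q^{-i}X).
\]
They have $I(\mathbf{y})\lesssim1$ by the divisor bound, so those with $i>\sigma$ contribute $\lesssim q^{-\sigma}X$. There are $O(q^{p(p-1)B-B})$ dependent tuples, and they contribute $\lesssim q^{2p\sigma-B}X\le q^{-\sigma}X$.

Finally, consider the sum of $I(\mathbf{y})\gamma(\mathbf{y})$ over all tuples. Fix $D_1$, $D_2$ and $y_2,\ldots,y_{p-1}$, and let $z_1\in R$ define the finite part of $D_1+D_2$. The vanishing condition and the condition $y_1\in\cC$ depend only on the class of $y_1$ modulo $zz_1A_{<p(B-j-p\sigma)}$. These classes are progressions of codimension $p(j+p\sigma)\le\ell/5$, so $\beta_{pB}-1$ has mean $O(q^{-4\ell/5})$ on each of them by Lemma \ref{betalemma}. The whole sum is thus $\lesssim q^{2p\sigma-4\ell/5}X\le q^{-\sigma}X$.
\end{proof}

\subsection{A weight on derivatives}

\begin{proposition}\label{nuprop}
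For $100p\ell\le M\le3N$ and $\iota\in\{0,1\}$, there is a function $\nu^{\iota}_M\colon A_{<M}\to\R_{\ge0}$ such that
\begin{enumerate}
 \item $\nu_M^{\iota}(f)$ depends only on $f'$;
 \item if $\nu_M^0(f)\ne0$ then $f'$ is friable, while if $\nu_M^1(f)\ne0$ then $f'$ is the product of a friable polynomial and a prime of degree $5\ell$;
 \item $\nu_M^{\iota}-1$ is balanced to depth $\kappa$.
\end{enumerate}
\end{proposition}
\begin{proof}
For $\iota=0$, let $\cX=\cX_{ph}$. For $\iota=1$, let $\cX$ consist of the products of an element of $\cX_{ph-5\ell}$ with a prime of degree $5\ell$. In both cases $q^{ph}\lesssim|\cX|$, and the elements of $\cX$ are primitive of height $h$. Set
\[
 \nu^{\iota}_M(f):=q^{ph}\,\E_{x\in\cX}\,1_{x\text{ regular}}\,1_{x\mid f'}\,\beta_{pB}(f'/x).
\]
Then (1) and (2) hold, and $\nu_M^{\iota}\lesssim1$.

Take a progression of codimension at most $\kappa$, with modulus $z_0$, and put $z=z_0^p\in R$ and $j=\kappa+p$. Since $p(h+B-j)+1\le M-p\kappa$, the progression is a union of cosets of $zA_{<p(h+B-j)+1}$. Differentiation maps each of these, with fibres of equal size, onto a coset $\cK$ of $z\cD(h+B-j)$ in $\cD(h+B)$. It thus suffices to calculate the mean of our weight as $f'$ runs over $\cK$.

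Let $x\in\cX$ be regular. The kernel of $\cD(h+B-j)\to A/x$ is $xL_x(B-j)$, and $j\le\sigma/2$. By \eqref{latticeeqn}, the image therefore has dimension $ph$, so the map is surjective. As $z$ is coprime to $x$, exactly a proportion $q^{-ph}$ of $\cK$ is divisible by $x$. The quotients by $x$ form a coset of $zL_x(B-j)$ in $L_x(B)$. This coset has $q^{(p-1)(\sigma-j)}$ elements, and it equals $L_x\cap\cC$ for one of the $q^{pj}$ cosets $\cC$ of Lemma \ref{momentlemma}.

Using Lemma \ref{reglemma}, the difference between the mean and $1$ is thus
\[
 \lesssim q^{-\sigma/2}+q^{-(p-1)(\sigma-j)}\sum_{\cC}\ q^{-ph}\sum_{x\text{ regular}}\Bigl|\sum_{y\in L_x\cap\cC}(\beta_{pB}(y)-1)\Bigr|.
\]
Because $p-1$ is even, H\"older's inequality and Lemma \ref{momentlemma} show that the second term is $\lesssim q^{(2p-1)j-\sigma/(2p-2)}\lesssim q^{-\kappa}$.
\end{proof}

\section{Averaging over directions}\label{avsn}

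A function which is constant along lines has Fourier transform supported on the characters orthogonal to those lines. We now show that a character can only be orthogonal to many directions if it is constant on large progressions, where our weights are balanced.

\subsection{Characters of small rank}

For a function $\gamma$ on $A_{<M}$ and an $\F_q$-linear form $\eta$ on the same space, write $\hat{\gamma}(\eta)=\E_f\,\gamma(f)\psi(-\eta(f))$.

\begin{lemma}\label{ranklemma}
Let $\gamma$ be a function on $A_{<M}$ which is balanced to depth $\kappa/2$, where $M\ge\ell$. Take $0\ne w\in A$ and $i,j\ge1$ such that $wA_{<p(i+j-1)}$ is a subspace of $A_{<M}$ of codimension at most $\kappa/4$. Let $\rk(\eta)$ denote the rank of the bilinear form $(f,z)\mapsto\eta(wfz)$ on $A_{<pi}\times R_{<j}$. Then
\[
 \sum_{\eta}q^{-\rk(\eta)}|\hat{\gamma}(\eta)|^2\lesssim q^{-\min(i,j,r)}.
\]
\end{lemma}
\begin{proof}
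Put $r_0=\min(i,j,r)-1$. Parseval's identity deals with the forms of rank greater than $r_0$, so assume that $\rk(\eta)\le r_0$. We use a standard argument for Hankel matrices (cf.\ \cite{elkies}).

Fix $0\le t<p$, and set $\eta_t(y)=\eta(wT^ty)$ for $y\in R_{<i+j-1}$. The form $\eta_t(yz)$ on $R_{<i}\times R_{<j}$ has rank at most $r_0$. Hence there is a non-zero $y_t\in R_{<r_0+1}$ with $\eta_t(y_tU^e)=0$ for all $0\le e<j$. We claim that this vanishing continues for all $e\le i+j-2r_0-2$. If $e$ were the first failure, consider the matrix of the form on the vectors
\[
 y_tU^{e-j+1},\ldots,y_tU^{e-j+1+r_0}\in R_{<i},\qquad U^{j-1-r_0},\ldots,U^{j-1}\in R_{<j}.
\]
Its antidiagonal entries are non-zero, and the entries above them vanish. It thus has rank $r_0+1$, a contradiction.

Setting $z=\prod_ty_t\in R_{<pr_0+1}$, we deduce that $\eta$ annihilates the subspace
\[
 wzA_{<p(i+j-1-(p+1)r_0)},
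\]
whose codimension is at most $\kappa/4+p(p+1)r\le\kappa/2$. For a given $z$, the sum of $|\hat{\gamma}(\eta)|^2$ over the annihilator of this subspace is the mean square of the means of $\gamma$ on its cosets, so is $\lesssim q^{-2\kappa}$. There are at most $q^{pr}$ choices for $z$, and $pr-2\kappa\le-r$.
\end{proof}

\subsection{The Wronskians}

\begin{definition}
Take $100p\ell\le m\le N$, $a\in\cM_m$ and $v\in A_{<pk}$. We set
\[
 \nu^{\iota}(a,v):=\nu^{\iota}_{m+p^2k}(av^{p-1})
\]
for $v\ne0$, and $\nu^{\iota}(a,0):=0$.
\end{definition}

By \eqref{wronskeqn}, for fixed $v$ this weight depends only on $a'v-av'$. If it is non-zero, then that Wronskian factorises as in Proposition \ref{nuprop}(2), because $\deg v<5\ell$.

\begin{proposition}\label{wronskprop}
We have $\E_{a\in\cM_m}\bigl|\E_{v\in A_{<pk}}\nu^{\iota}(a,v)-1\bigr|^2\lesssim q^{-k}$.
\end{proposition}
\begin{proof}
For $v\ne0$, define $\gamma_v(f)=\nu^{\iota}(T^m+f,v)-1$ on $A_{<m}$, and put $\gamma_0=0$. Since $v=0$ occurs with probability $q^{-pk}$, it suffices to bound the mean square of $\E_v\gamma_v$. The map $f\mapsto(T^m+f)v^{p-1}$ sends progressions to progressions, increasing the codimension by $p^2k\le\kappa/2$. Hence $\gamma_v$ is balanced to depth $\kappa/2$.

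Take $w=1$, $i=k$ and $j=\lfloor m/p\rfloor-k$ in Lemma \ref{ranklemma}. The function $\gamma_v$ is invariant under $vR_{<j}$, so $\hat{\gamma}_v(\eta)=0$ unless $\eta(vR_{<j})=0$. For a given $\eta$, the latter condition holds for a proportion $q^{-\rk(\eta)}$ of all $v$. Parseval and Cauchy--Schwarz then give
\[
 \E_f|\E_v\gamma_v(f)|^2=\sum_{\eta}|\E_v\hat{\gamma}_v(\eta)|^2\le\E_v\sum_{\eta}q^{-\rk(\eta)}|\hat{\gamma}_v(\eta)|^2\lesssim q^{-k}.\qedhere
\]
\end{proof}

\subsection{The determinant}

The component $z$ of a direction has no effect on $W_1$ or $W_2$. We can therefore use it to average the weight attached to $c$ separately.

\begin{proposition}\label{detprop}
Take $100p\ell\le n\le m\le N$, and set
\[
 i=\lfloor n/p\rfloor-r,\qquad j=\lfloor m/p\rfloor-i,\qquad\beta=\beta_{m+pk+pr}.
\]
Then for all non-zero $v_1,v_2\in A_{<pk}$,
\[
 \E_{a\in\cM_m,\,b\in\cM_n}\bigl|\E_{z\in R_{<j}}\,\beta(av_2-bv_1z)-1\bigr|^2\lesssim q^{-r/2}.
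\]
\end{proposition}
\begin{proof}
We have $i,j\ge r$ and $p(j-1)<m-n+pr$, so the argument of $\beta$ lies in its domain. It suffices to prove the bound with $b=b_0+f$, where $b_0\in\cM_n$ is fixed and $f$ runs over $A_{<pi}$. Put $M=m+pk$, and define
\[
 \gamma_z(y):=\beta(y-b_0v_1z)-1\qquad(y\in A_{<M}).
\]
These functions are balanced to depth $\kappa/2$, by Lemma \ref{betalemma}. Both $av_2$ and $fv_1z$ lie in $A_{<M}$, and the elements $av_2$ make up a proportion $q^{-pk}$ of that space. The required mean is thus at most $q^{pk}$ times
\[
 \E_{y,f}\bigl|\E_z\gamma_z(y-fv_1z)\bigr|^2=\E_{z,\tilde z}\sum_{\eta}\hat{\gamma}_z(\eta)\overline{\hat{\gamma}_{\tilde z}(\eta)}\;1_{\eta(v_1(z-\tilde z)A_{<pi})=0}.
\]
Take $w=v_1$ in Lemma \ref{ranklemma}; the codimension there is at most $pk+2p$. For fixed $\eta$ and $z$, the last condition holds for a proportion $q^{-\rk(\eta)}$ of all $\tilde z$. Using $2|\hat{\gamma}_z\hat{\gamma}_{\tilde z}|\le|\hat{\gamma}_z|^2+|\hat{\gamma}_{\tilde z}|^2$, the expression is at most
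\[
 \E_z\sum_{\eta}q^{-\rk(\eta)}|\hat{\gamma}_z(\eta)|^2\lesssim q^{-r}.
\]
The result follows because $pk\le r/2$.
\end{proof}

\section{Equidistribution to prime moduli}\label{primesn}

\subsection{The exponential sum}

\begin{theorem}\label{mainthm}
Let $q$ be a power of an odd prime $p$, and let $d\ge2$ be either $2$ or a power of $p$. There exists $\delta=\delta(p,d)>0$ with the following property. If $(g,d)$ is admissible with $g$ of size at most $\delta N$, and $\cP\subset\cM_N$ is a progression of codimension at most $\delta N$, then
\[
 \sum_{\substack{P\in\cP\\ P\text{ prime}}}\psi\Bigl(\sum_{P(x)=0}\frac{g(x)}{P'(x)^d}\Bigr)=O_{q,d}(q^{(1-\delta)N}).
\]
\end{theorem}
\begin{proof}
We may assume that $N$ is large. Since $F$ is supported on squarefree polynomials, $N$ times the sum in question equals
\[
 \sum_{f\in\cM_N}\Lambda(f)F(f)=-\sum_{m+n=N}m\sum_{a\in\cM_m}\sum_{b\in\cM_n}\mu(a)F(ab).
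\]
Interchanging $a$ and $b$ where necessary, it suffices to obtain a power saving in the mean of each of the two functions $G$ of \S\ref{linesn}, uniformly for $m\ge n$.

We will choose a family of directions, and for each of them a weight $0\le w\lesssim1$ on $\cM_m\times\cM_n$ which is constant on lines and supported on good lines. Proposition \ref{lineprop} then gives $\E_{a,b}\,Gw\lesssim q^{-\delta_1N}$. If the average $\bar{w}$ of the weights over the family satisfies
\begin{equation}\label{covereqn}
 \E_{a,b}\,|\bar{w}(a,b)-1|\lesssim q^{-k/2},
\end{equation}
it follows that $\E_{a,b}\,G\lesssim q^{-\delta_1N}+q^{-k/2}$, as required. Set $\eps_0=1/(1000dQ)$. We will take $\delta\le\eps_0^2/2$, so that the hypotheses of \S\ref{linesn} on $g$ and $\cP$ hold in both of the cases below.

First assume that $n\le\eps_0N$, and take $\eps=\eps_0$. For $v\in A_{<pk}$, we use the direction $(v,0,1)$ and the weight $w=\nu^1(a,v)$, noting that $w=0$ when $v=0$. The degree condition on directions holds because $m\ge N/2\ge500dQ\ell$. The polynomial $c=-bv$ has degree between $\deg v$ and $4\ell$, so $w$ is supported on good lines. Proposition \ref{wronskprop} gives \eqref{covereqn}.

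Now assume that $n>\eps_0N$, and take $\eps=\eps_0^2$, so that $n\ge1000dQ\ell$. Let $j$ and $\beta$ be as in Proposition \ref{detprop}. For $v_1,v_2\in A_{<pk}$ and $z\in R_{<j}$, we use the direction $(v_1,v_2,z)$ and the weight
\[
 w(a,b)=\nu^1(a,v_1)\,\nu^0(b,v_2)\,\beta(av_2-bv_1z)\,1_{P_0\nmid z}.
\]
Here, $P_0$ is the unique prime of degree $5\ell$ dividing $W_1$ when the first factor is non-zero. The weight vanishes if $v_1v_2z=0$. Otherwise we do have a direction, since $\deg V_1\le m-n+\ell$. On the support of $w$ we have $\deg c\ge m-\ell\ge\deg V_i$, so $w$ is supported on good lines.

For fixed $a$ and $v_1$, the proportion of $z\in R_{<j}$ divisible by $P_0$ is $q^{-\min(j,5\ell)}\le q^{-r}$. We may therefore omit the last factor of $w$ when checking \eqref{covereqn}. Averaging over $z$, Proposition \ref{detprop} then allows us to omit $\beta$, with a mean error $\lesssim q^{-r/4}$. What remains is
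\[
 \bigl(\E_{v_1}\nu^1(a,v_1)\bigr)\bigl(\E_{v_2}\nu^0(b,v_2)\bigr),
\]
so \eqref{covereqn} follows from Proposition \ref{wronskprop}.
\end{proof}

\subsection{Fermat quotients}\label{fermatsn}

We identify $\bT$ with $T^{-1}\F_q[[T^{-1}]]$, and call the coefficients of $T^{-1},\ldots,T^{-L}$ the first $L$ digits. Write $e(\xi)$ for the value of $\psi$ on the coefficient of $T^{-1}$ in $\xi$. The characters of $\bT$ are then the maps $\xi\mapsto e(h\xi)$ for $h\in A$. For $f\in A$ and $P$ prime, partial fractions give
\begin{equation}\label{eeqn}
 e(f/P)=\psi\Bigl(\sum_{P(x)=0}\frac{f(x)}{P'(x)}\Bigr).
\end{equation}

Take $\alpha\in\F_q(T)^{\times}$, and ignore the finitely many primes at which it is not a unit. If $\deg P=N$, then $\alpha^{q^N}-\alpha\equiv\alpha P\phi_P(\alpha)$ modulo $P^2$. Differentiating gives
\begin{equation}\label{fermateqn}
 \phi_P(\alpha)\equiv-\frac{\alpha'}{\alpha P'}\pmod P.
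\end{equation}
In particular, the Fermat quotients all vanish if $\alpha'=0$, that is, if $\alpha$ is a $p$th power.

\begin{corollary}\label{fermatcor}
Let $q$ be odd, and assume that $\alpha\in\F_q(T)^{\times}$ is not a $p$th power. For any $L\ge0$, the proportion of primes $P$ of degree $N$ for which the first $L$ digits of $\phi_P(\alpha)/P$ take prescribed values is
\[
 q^{-L}+O_{q,\alpha}(q^{-\delta N}),
\]
where $\delta>0$ depends only on $p$. In particular, the points $\phi_P(\alpha)/P$ become equidistributed in $\bT$ as $N\to\infty$.
\end{corollary}
\begin{proof}
By \eqref{eeqn} and \eqref{fermateqn}, the Weyl sum $\sum_Pe(h\phi_P(\alpha)/P)$ for $h\ne0$ is the sum of Theorem \ref{mainthm}, with $d=2$, $g=-h\alpha'/\alpha$ and $\cP=\cM_N$. Let $\delta_0$ be the exponent in that theorem, and put $L_0=\lfloor\delta_0N/2d\rfloor$. For $L\le L_0$, we expand the condition on the digits in the characters indexed by $h\in A_{<L}$, and use that there are $\gg q^N/N$ primes of degree $N$. This gives the result with an error $O(Nq^{-\delta_0N})$. For $L>L_0$, both the proportion and $q^{-L}$ are bounded by their counterparts for the first $L_0$ digits, which are $O(q^{-L_0})$.
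\end{proof}

\begin{example}[Several bases]
Let $q$ be odd, and take $\alpha_1,\ldots,\alpha_t\in\F_q(T)^{\times}$. Let $\mathbb{H}\subset\bT^t$ be the closed subgroup annihilated by all $(h_i)\in A^t$ with $\sum_ih_i\alpha_i'/\alpha_i=0$. By \eqref{fermateqn}, the points $(\phi_P(\alpha_i)/P)_i$ lie in $\mathbb{H}$. Every non-trivial character of $\mathbb{H}$ comes from a tuple for which $g=-\sum_ih_i\alpha_i'/\alpha_i$ is non-zero. Theorem \ref{mainthm} thus shows that these points are equidistributed in $\mathbb{H}$.
\end{example}

It remains to treat even $q$.

\begin{proposition}\label{char2}
If $q$ is even, then for every $\alpha\in\F_q(T)^{\times}$, all but finitely many of the points $\phi_P(\alpha)/P$ lie in a fixed proper open subgroup of $\bT$.
\end{proposition}
\begin{proof}
We may assume that $\alpha'\ne0$. Choose non-zero $h,u\in A$ with $h\alpha'/\alpha=u^2$. Since $\psi(y^2)=\psi(y)$, equations \eqref{eeqn} and \eqref{fermateqn} give
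\[
 e(h\phi_P(\alpha)/P)=\psi\Bigl(\Bigl(\sum_{P(x)=0}\frac{u(x)}{P'(x)}\Bigr)^2\Bigr)=e(u/P).
\]
This equals $1$ as soon as $\deg P\ge\deg u+2$.
\end{proof}

\begin{example}
For $q=2$ and $\alpha=T$, we may take $h=T$ and $u=1$. Thus the second digit of $\phi_P(T)/P$ vanishes for every prime $P$ of degree at least $2$.
\end{example}

\subsection{Purely inseparable congruences}

Let $d>1$ be a power of $p$, and assume that $\alpha\in\F_q(T)$ is not a $p$th power, so that $X^d-\alpha$ is irreducible. Modulo any prime $P$ at which $\alpha$ is integral, this polynomial has a unique root $\xi_P$.

\begin{corollary}\label{rootcor}
For every odd $q$, the points $\xi_P/P$ become equidistributed in $\bT$. More precisely, the estimate of Corollary \ref{fermatcor} holds for them, with the exponent and the implied constant now also depending on $d$.
\end{corollary}
\begin{proof}
Because $\psi(y^d)=\psi(y)$, equation \eqref{eeqn} gives
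\[
 e(h\xi_P/P)=\psi\Bigl(\sum_{P(x)=0}\frac{h(x)^d\alpha(x)}{P'(x)^d}\Bigr).
\]
For $h\ne0$, the function $g=h^d\alpha$ has non-zero derivative, so $(g,d)$ is admissible. The proof of Corollary \ref{fermatcor} now applies.
\end{proof}

\begin{remark}
The exponents obtained here are effective but extremely small, since the saving in Proposition \ref{lineprop} is halved at each application of Cauchy--Schwarz. Our arguments depend throughout on the derivation of $\F_q[T]$, and they give no information about the original conjectures over $\Z$.
\end{remark}

\end{document}
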